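# Logarithmically many decision rounds find a matching, and linear matroid parity is in quasi-NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anari and Vazirani showed that a minimum-weight perfect matching in a general graph with small weights can be found in NC, given an oracle for the weighted decision problem. We reduce the number of adaptive oracle rounds to $2\lceil\log_2 n\rceil$; their analysis gives $O(\log^4 n)$ even without weights. We also remove the oracle with circuits of size $n^{O(\log n)}$ and depth $O(\log^2 n)$, improving the size $n^{O(\log^2 n)}$ and depth $O(\log^3 n)$ of Svensson and Tarnawski. Finally, we give a quasi-NC algorithm for linear matroid parity, answering a question left open by Gurjar, Oki and Raj.

## 1. Introduction

Weights are *small* if they are integers of polynomial magnitude. MWPM stands for minimum-weight perfect matching. Given a graph with small weights and a number $W$, the oracle $\mathcal O$ says whether there is a perfect matching of weight at most $W$. A weight function *isolates* a member of a family of sets if that member is its unique minimizer in the family.

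### Previous results

**With the oracle.** Anari and Vazirani [AV] find an MWPM in NC using $\mathcal O$, and deduce a pseudo-deterministic RNC algorithm. This extends the bipartite result of Goldwasser and Grossman [GG]. Their analysis gives $O(\log^4 n)$ adaptive rounds for finding a perfect matching: $O(\log^3 n)$ iterations in each of $O(\log n)$ levels of recursion. Weights require a further recursion.

**Without the oracle.** Fenner, Gurjar and Thierauf [FGT] put bipartite matching in quasi-NC. In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] put weighted bipartite matching and linear matroid intersection in NC; see also [KS]. Those results do not cover general graphs. There the best bound I know is that of Svensson and Tarnawski [ST]: time $O(\log^3 n)$ on $n^{O(\log^2 n)}$ processors.

**Linear matroid parity.** The input is a matrix of full row rank whose columns are partitioned into $m$ pairs, called *lines*. A *parity base* is a column basis that is a union of lines. Finding one generalizes both matching and linear matroid intersection, and is in RNC [Lov, NSV]. Gurjar, Oki and Raj [GOR] gave a quasi-NC algorithm for the fractional relaxation. They left the problem itself open, noting that no description of its polytope is known.

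### New results

**Theorem 1.** An MWPM in an $n$-vertex graph with small weights can be found deterministically with polynomially many processors, in depth $O(\log^3 n)$, using $2\lceil\log_2 n\rceil$ rounds of parallel queries to $\mathcal O$.

**Theorem 2.** There is an explicit family of $n^{O(\log n)}$ weight functions, with values at most $n^{O(\log n)}$, with the following property. For every integer-weighted $n$-vertex graph that has a perfect matching, some function in the family isolates one of the MWPMs. Hence, for small weights, an MWPM can be found without an oracle by uniform circuits of size $n^{O(\log n)}$ and depth $O(\log^2 n)$.

**Corollary 3.** For small weights, an MWPM can be found in pseudo-deterministic $\mathrm{RNC}^3$ with $O(\log^2 n)$ random bits.

**Theorem 4.** There is an explicit family of $2^{O(\log^5 m)}$ weight functions on $m$ lines, with values at most $2^{O(\log^5 m)}$, with the following property. For every integer-weighted instance over any field that has a parity base, some function in the family isolates one of the minimum-weight parity bases. Hence, over $\mathbb Q$ or a finite field, a minimum-weight parity base for small weights can be found in quasi-NC.

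These results do not put general matching in NC. Theorem 1 queries weighted complete graphs, so it does not replace the separate theorem of [AV] on minor-closed classes.

### Ideas and credit

Section 2 gives a direct proof of a form of Edmonds' blossom duality [Edm]. Its description of blossoms by thresholds is due to Cygan, Gabow and Sankowski [CGS].

Section 3 builds on the scale-doubling framework of [FGT, ST]. Rigid ("contractible") sets, node weights and the counting of alternating walks come from [ST], where each doubling spends $O(\log n)$ weight functions on chains of tight sets. We carry an invariant about differences of nested sets from one scale to the next, so two functions per doubling suffice.

Section 5 proves a new statement about projections of the set of MWPMs. Section 6 transfers it to matroid parity through the optimality certificate of Iwata and Kobayashi [IK], so no description of the parity polytope is needed.

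## 2. Preliminaries

We identify edges and edge sets with their indicator vectors. $E[S]$ is the set of edges with both ends in $S$. The *degree* of a vector at a vertex is the sum of its entries on the incident edges.

**Lemma 5** (standard hashing [FKS]). For a prime $p$, put $w_p(j)=2^{hj}\bmod p$ for $1\le j\le m$. Given $s$ nonzero vectors in $\mathbb Z^m$ with entries of absolute value less than $2^h$, all but at most $sh(m+1)$ primes satisfy $w_p\cdot z\ne0$ for every given vector $z$.

*Proof.* If $w_p\cdot z=0$, then $p$ divides $\sum_j z_j2^{hj}$. This is a nonzero integer of absolute value less than $2^{h(m+1)}$. ∎

### Near-perfect matchings

Let $G$ have an even number $n$ of vertices and edge weights $c$. Make $G$ complete by giving non-edges a sufficiently large integer weight. If $G$ has a perfect matching, this does not change its MWPMs. Otherwise every perfect matching uses an added edge, which we can detect.

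Fix a vertex $\rho$ and let $U$ be the set of other vertices. A *near-perfect matching* (NPM) of $U$ covers all vertices but one, which it *exposes*. Define:

- $\mu(u)=\mu_c(u)$, the least weight of an NPM exposing $u$;
- $\Phi(c)$, the set of NPMs that attain this minimum for the vertex they expose;
- $\kappa(uv)=c(uv)+\mu(u)+\mu(v)$, for distinct $u,v\in U$.

The MWPMs of $G$ are the sets $\rho u+M$, where $u$ minimizes $c(\rho u)+\mu(u)$ and $M\in\Phi(c)$ exposes $u$.

If an NPM $M$ exposes $u$, then $\kappa(M)=c(M)-\mu(u)+\sum_v\mu(v)$. Thus $\Phi(c)$ is exactly the set of $\kappa$-cheapest NPMs. Call a loopless multigraph with edge costs *critical* if every vertex is exposed by some cheapest NPM. The complete graph on $U$ with costs $\kappa$ is critical.

**Lemma 6.** A critical multigraph with more than one vertex has an odd cycle $C$, consisting of edges of minimum cost, whose contraction is again critical.

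*Proof.* Write $\kappa$ for the costs. The symmetric difference of cheapest NPMs exposing $u\ne v$ contains an alternating $u$–$v$ path. Flipping this path in both matchings preserves their total cost, so both results are cheapest.

Apply this to the ends of an edge $uv$ of minimum cost $t$. The path and $uv$ form an odd cycle $C$. For $x\in C$, let $N_x$ consist of the perfect matching of $C-x$ and the edges outside $C$ of the matching that exposed $u$. Both $N_u$ and $N_v$ are cheapest.

The sum $\kappa(N_x)+\kappa(N_y)+\kappa(xy)$ is the same for all edges $xy$ of $C$. For $xy=uv$, each term has its least possible value. Hence every edge of $C$ costs $t$, and every $N_x$ is cheapest.

Every NPM of the contraction extends to the original graph by adding $(|C|-1)/2$ edges of $C$, at a fixed cost. It therefore suffices to expose each $x\notin C$ by a cheapest NPM with that many edges of $C$.

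Let $M$ be cheapest and expose $x$. Follow the alternating path of $M\triangle N_u$ from $x$ until it first meets $C$, at $y$. It arrives by an edge of $M$. This initial piece is the entire $x$–$y$ path of $M\triangle N_y$. Flipping it in $N_y$ gives the required matching. ∎

Apply Lemma 6 repeatedly until $U$ is a single node. The vertex sets of all nodes that occur, including singletons, are *blossoms*. A non-singleton blossom $S$ is a cycle of blossoms $A_0,\dots,A_{2k}$. Its cycle edges are $f_i=b_ia_{i+1}$, where $a_i,b_i\in A_i$ and indices are modulo $2k+1$.

For $u\in A_i$, define an NPM $M_{S,u}$ of $S$ exposing $u$ recursively. Take $f_{i+1},f_{i+3},\dots,f_{i+2k-1}$, the matching $M_{A_i,u}$, and, in every other $A_j$, the recursive matching exposing the endpoint of the chosen cycle edge. Put $M_u=M_{U,u}$. For $u,v$ in a blossom $S$,
$$M_u-M_v=M_{S,u}-M_{S,v}.\tag{1}$$

### The threshold family

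A *member* (for $c$) is the vertex set of a component of the graph $(U,\{e:\kappa(e)\le t\})$, for some real $t$. The members form a laminar family containing $U$ and all singletons. We view it as a rooted tree.

An edge $e$ is *tight* if its ends are not connected by edges of cost less than $\kappa(e)$. For a non-singleton member $X$, let $E_X$ be the set of tight edges joining different children of $X$. All of them have the same $\kappa$-cost $t_X$, the threshold at which $X$ first appears. The sets $E_X$ partition the tight edges.

A vector is *$c$-neutral* if it is supported on tight edges, has degree zero everywhere, and sums to zero on $E[S]$ for every member $S$.

**Lemma 7.**

(a) Every member is a blossom, and every $M_u$ lies in $\Phi(c)$.

(b) An NPM lies in $\Phi(c)$ if and only if all its edges are tight and it has $(|S|-1)/2$ edges inside every member $S$.

(c) Every $c$-neutral vector $z$ satisfies $c\cdot z=0$.

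(d) Replacing $c$ by $c^\flat(e)=|\{f:\kappa(f)<\kappa(e)\}|$ preserves $\Phi$, the members and the tight edges.

(e) Let $c,w$ be integral, with $0\le w\le P$. Let $K>nP$ and $c'=Kc+w$. For each exposed vertex, $\Phi(c')$ consists of the $w$-cheapest matchings of $\Phi(c)$ exposing that vertex. Every member for $c$ is a member for $c'$, and every $c'$-tight edge is $c$-tight. Every $c'$-neutral vector $z$ satisfies $w\cdot z=0$.

*Proof.* The contracted cycles have nondecreasing edge costs. Once those of edge cost at most $t$ have been contracted, each node is internally connected by edges of cost at most $t$, and no such edge joins two nodes. So every member is a blossom, and in particular is odd.

If there are $k_t$ components at threshold $t$, a matching has at most $(|U|-k_t)/2$ edges of cost at most $t$. Each $M_u$ attains this bound for all $t$ simultaneously. Hence the cheapest NPMs are exactly those attaining all these bounds, which is the condition in (b). This proves (a) and (b).

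For (c), we have $c\cdot z=\kappa\cdot z=\sum_Xt_X\,z(E_X)=0$.

For (d), the characterization by bounds depends only on the order of the costs. So $\Phi(c)$ is also the set of $c^\flat$-cheapest NPMs. These expose every vertex, so $\mu_{c^\flat}$ is constant. The new $\kappa$ therefore orders the edges as the old one did.

The first assertion of (e) is immediate. It gives $0\le\kappa_{c'}-K\kappa_c\le nP<K$, so strict inequalities between $\kappa_c$-values persist. This gives the assertions about members and tight edges. A $c'$-neutral vector is consequently $c$-neutral, and (c) applies to both weights. ∎

### Ports and traces

For $M\in\Phi(c)$ and a member $S$, the *port* of $S$ is its unique vertex not matched inside $S$. A *pair* $(S,S')$ consists of members $S'\subseteq S$, and its *size* is $|S\setminus S'|$. The *trace* of $M$ on this pair is $M\cap(E[S]\setminus E[S'])$.

**Exchange property.** Suppose $M,M'\in\Phi(c)$ have the same ports at $S$ and at $S'$. Replacing the trace of $M$ by that of $M'$ gives a matching in $\Phi(c)$ that exposes the same vertex as $M$.

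Indeed, both traces cover the same vertices. Each $E_X$ is contained in or disjoint from $E[S]\setminus E[S']$, and all matchings of $\Phi(c)$ have the same number of edges in $E_X$. So Lemma 7(b) applies.

A pair is *rigid* in $\Phi(c)$ if its two ports determine its trace. A member $S$ is *rigid* if its port determines $M\cap E[S]$. This is the special case in which $S'$ is a singleton.

## 3. Doubling the scale with two weight functions

The *atoms* at scale $\lambda\ge1$ are the maximal members of size at most $\lambda$. They partition $U$.

Let $H(c,\lambda)$ be the multigraph on the atoms whose edges are the tight edges joining sibling atoms. Equivalently, these are the tight edges between atoms that leave no member of size greater than $\lambda$. An edge between atoms $A$ and $B$ has *length* $|A|+|B|$.

An integer vector $z$ on these edges is *balanced* if it has degree zero at every atom. Its *norm* is $\sum_e|z_e|\,\mathrm{length}(e)$.

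Call $c$ **$\lambda$-good** if:

- **(G1)** every member of size at most $\lambda$ is rigid;
- **(G2)** every pair of size at most $\lambda$ has at most $n^6$ different traces;
- **(G3)** every nonzero balanced vector on $H(c,\lambda)$ has norm greater than $4\lambda$.

Every $c$ is $1$-good. Pairs have even size, so (G1) and (G2) are trivial. A nonzero balanced vector on a simple graph has $\ell_1$-norm at least $4$, which gives (G3).

Let $\mathcal W$ consist of the functions of Lemma 5 on the edges inside $U$, for the first $n^a$ primes, with $h=\lceil\log_2(80n+1)\rceil$. Here $a$ is a sufficiently large absolute constant. Let $P=n^{O(1)}$ bound their values, and put $K=nP+1$.

**Proposition 8.** If $c$ is integral and $\lambda$-good, there are $w_1,w_2\in\mathcal W$ such that $K^2c+Kw_1+w_2$ is $2\lambda$-good.

The proof has three steps.

### Step 1: make all pairs of size at most $2\lambda$ rigid

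We first observe the following for $M\in\Phi(c)$.

> $(*)$ If $Q$ is a union of sibling atoms at scale $\lambda$ and $|Q|\le2\lambda$, then $M\cap E[Q]$ is determined by the set of vertices it covers.

Take two such matchings covering the same vertices. Their edges between atoms meet the same atoms, once each. The difference of these edge sets is balanced and has norm at most $2|Q|\le4\lambda$, so it is zero by (G3). All the ports of these atoms then agree, and (G1) proves $(*)$.

We claim that each pair $(S,S')$ of size at most $2\lambda$ has $n^{O(1)}$ traces. By (G2), we may assume its size exceeds $\lambda$.

Let $X$ be the smallest member containing $S'$ with $|X\setminus S'|>\lambda$, and let $Y$ be its child containing $S'$. The pairs $(S,X)$ and $(Y,S')$ have size at most $\lambda$, so (G2) applies to them. It remains to count the traces on $(X,Y)$.

At most one child $Z\ne Y$ of $X$ has size greater than $\lambda$. Let $Q$ be the union of the children other than $Y$ and $Z$. The trace has three parts:

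1. At most two edges of $E_X$ incident with $Y$ or $Z$.
2. The edges inside $Q$. By $(*)$, they are determined by the first part and the port of $X$.
3. The edges inside $Z$, if $Z$ exists. Choose a minimal member $Z_0\subseteq Z$ of size greater than $\lambda$. Then (G2) applies to $(Z,Z_0)$, and $(*)$ shows that the port of $Z_0$ determines the edges inside it.

This proves the claim, with an absolute exponent.

There are $O(n^2)$ pairs. By Lemma 5, some $w_1\in\mathcal W$ gives distinct weights to distinct traces of each pair of size at most $2\lambda$. Put $c_1=Kc+w_1$. If two matchings of $\Phi(c_1)$ had equal ports but different traces on such a pair, an exchange in $\Phi(c)$ would make one of them $w_1$-cheaper. Hence:

> **(R)** Every pair of members for $c$ that has size at most $2\lambda$ is rigid in $\Phi(c_1)$.

The rest of the proof uses only (R) about $w_1$.

### Step 2: list the short balanced vectors

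Put $H=H(c,2\lambda)$. A balanced vector on $H$ of norm at most $\lambda$ involves only atoms of size at most $\lambda$. It is then also balanced on $H(c,\lambda)$, with the same norm, and so is zero.

The *alternating vector* of a walk $e_1,e_2,\dots$ is $e_1-e_2+\cdots$. For each ordered pair of vertices of $H$ and each parity, fix a shortest walk between them whose number of edges has that parity, if one exists. Such a walk has at most $2n$ edges. Let $\mathcal D$ contain the alternating vectors of these walks, the single edges, and the negatives of all these vectors.

**Claim.** Every balanced vector $y$ of norm at most $8\lambda$ is a sum of at most $40$ elements of $\mathcal D$.

*Proof.* Take $|y_e|$ copies of each edge $e$, with the sign of $y_e$. Pairing positive with negative copies at each vertex decomposes $y$ into closed walks with alternating signs. Each walk gives a nonzero balanced vector, so there are fewer than $8$ walks.

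Cut each walk by repeatedly removing the longest initial segment of length at most $\lambda/2$, possibly empty, and then one edge. A segment and its following edge together have length greater than $\lambda/2$. So there are at most $2\cdot16+8$ pieces in total.

Compare a segment with the fixed shortest walk having the same ends and parity. The difference of their alternating vectors is balanced and has norm at most $\lambda$. It is therefore zero. ∎

For an atom $A$ of $H$ and $u\in A$, let $I_{A,u}$ be the matching inside $A$ used by the matchings of $\Phi(c_1)$ with port $u$. It exists because $u$ can be exposed, and it is unique by (R). For an edge $e=uv$ of $H$ with $u\in A$ and $v\in B$, define its *lift*
$$\hat e=e+I_{A,u}+I_{B,v}.$$
This extends to an injective linear map $y\mapsto\hat y$.

By Lemma 5, choose $w_2\in\mathcal W$ with $w_2\cdot\hat y\ne0$ for every nonzero sum $y$ of at most $40$ elements of $\mathcal D$. Put $c_2=Kc_1+w_2$. The Claim and Lemma 7(e) give:

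> **(N)** If $y$ is balanced on $H$, has norm at most $8\lambda$, and $\hat y$ is $c_2$-neutral, then $y=0$.

### Step 3: $c_2$ is $2\lambda$-good

Call members for $c$ *old* and members for $c_2$ *new*. Every old member is also new. All atoms in this step are at scale $2\lambda$, so every new atom is a union of old atoms.

**Proof of (G3).** Let $z$ be balanced on $H(c_2,2\lambda)$, with norm at most $8\lambda$. Consider an edge $e=uv$ joining new sibling atoms $A\ni u$ and $B\ni v$. Extend it to a perfect matching $J_e$ of $A\cup B$. Inside $A$ use a matching of $\Phi(c_2)$ exposing $u$, and inside $B$ use one exposing $v$.

The vector $\sum_ez_eJ_e$ is $c_2$-neutral:

- Its edges are $c_2$-tight.
- Its degrees vanish because $z$ is balanced.
- If a new member $S$ lies in a new atom $A$, then $J_e$ has $(|S|-1)/2$ edges in $S$ when $e$ meets $A$, and none otherwise. So the sum on $E[S]$ vanishes.
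- No edge of any $J_e$ leaves a larger member. The sum inside such a member is half the sum of the degrees there, which is zero.

Each old atom in $A\cup B$ has exactly one edge of $J_e$ leaving it. These edges are $c$-tight and leave no old member of size greater than $2\lambda$, so they form an edge set $y_e$ in $H$. Its norm is $|A|+|B|$, and (R) gives $J_e=\hat y_e$.

Thus $y=\sum_ez_ey_e$ is balanced, has norm at most $8\lambda$, and has a $c_2$-neutral lift. By (N), $y=0$. Since $y$ agrees with $z$ on edges between new atoms, $z=0$.

**A uniqueness fact.** Call $Q\subseteq U$ *clean* if $|Q|\le2\lambda$ and every old member contains $Q$, is contained in $Q$, or is disjoint from $Q$.

> $(**)$ If $Q$ is clean, and $M,M'\in\Phi(c_2)$ expose the same vertex and agree outside $E[Q]$, then $M=M'$.

If $Q$ lies in an old atom, that atom has the same port in both matchings, and (R) applies.

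Otherwise $Q$ is a union of old atoms, and no edge inside $Q$ leaves an old member of size greater than $2\lambda$. The two matchings cover the same vertices by edges of $E[Q]$. Let $y$ be the difference of their edge sets between old atoms. It is balanced on $H$ and has norm at most $2|Q|$. By (R), $M-M'=\hat y$. This vector is $c_2$-neutral by Lemma 7(b), so (N) gives $M=M'$.

**Proof of (G1).** A new member of size at most $2\lambda$ is clean by laminarity. The exchange property and $(**)$ show that it is rigid.

**Proof of (G2).** Let $(S,S')$ be a pair of new members with $|S\setminus S'|\le2\lambda$.

Suppose first that no old member lies strictly between $S'$ and $S$. Then $S\setminus S'$ is clean. By exchange and $(**)$, the trace is determined by three vertices: the two ports, and the vertex matched to the port of $S'$ within the trace, if there is one. So there are at most $n^3$ traces.

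Otherwise let $X'$ and $X$ be the smallest and largest old members between $S'$ and $S$. The preceding case applies to $(S,X)$ and to $(X',S')$. Their six determining vertices include the ports of $X$ and $X'$, which determine the trace on $(X,X')$ by (R). So there are at most $n^6$ traces.

This proves Proposition 8. ∎

## 4. The matching algorithms

Put $k=\lceil\log_2n\rceil$.

### Proof of Theorem 1

For polynomially many small weight functions, all values $\mu(u)$ can be found in one oracle round, by asking about every target weight in parallel.

We run phases $\lambda=1,2,\dots,2^{k-1}$. Each starts with a small $\lambda$-good weight function $c$ and uses two rounds.

*First round.* Find $\mu_c$, and from it the members and tight edges. Replace $c$ by $c^\flat$. By Lemma 7(d), goodness is preserved, and the weights are now less than $n^2$.

*Second round.* For every $w_1\in\mathcal W$, we test (R) for $c_1=Kc+w_1$. A matching of $\Phi(c_1)$ has port $p$ at $S$ exactly when it avoids all edges from $p$ to $S$. Prescribing the two ports of a pair therefore means forbidding an explicit edge set $D$.

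For every pair, choice of ports, edge $e\notin D$ and exposed vertex $u$, find the optimum for each of the weights
$$c_1,\qquad 2c_1+2\cdot\mathbf 1_D-\mathbf 1_e,\qquad 2c_1+2\cdot\mathbf 1_D+\mathbf 1_e.$$
The second optimum equals $2\mu_{c_1}(u)-1$ exactly when some matching of $\Phi(c_1)$ exposes $u$, has these ports, and contains $e$. The third equals $2\mu_{c_1}(u)$ exactly when some matching of $\Phi(c_1)$ exposes $u$, has these ports, and avoids $e$.

A pair is rigid exactly when no choice of ports allows both possibilities for an edge of $E[S]\setminus E[S']$. So the answers decide (R). They also give all the matchings $I_{A,u}$.

Take the first $w_1$ satisfying (R). Compute $\mathcal D$, list the sums in Step 2, and take the first suitable $w_2$. This requires no queries. Pass $c_2$ to the next phase.

In the last phase $U$ is the only atom at scale $2\lambda$, so we obtain every $I_{U,u}$. These lie in $\Phi$ of the original weights, because $\Phi$ only shrinks. Output $\rho u+I_{U,u}$ for the first $u$ minimizing the original $c(\rho u)+\mu(u)$.

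Between rounds we compute connected components, shortest walks with small lengths, and polynomially many inner products. All of this is in $\mathrm{NC}^2$. The total is $2k$ rounds and depth $O(\log^3n)$. ∎

### Proof of Theorem 2

Apply Proposition 8 at $k$ successive scales. We obtain $w_1,\dots,w_{2k}\in\mathcal W$ after which $U$ is rigid. Thus, for each $u$, the matchings of $\Phi(c)$ exposing $u$ have a unique lexicographic minimizer of $(w_1,\dots,w_{2k})$.

Extend these functions by zero on the edges at $\rho$. Let $w_{2k+1}(\rho u)$ be the index of $u$, and let $w_{2k+1}$ vanish elsewhere. Then
$$\sum_{i=1}^{2k+1}K^{2k+1-i}w_i$$
isolates one of the MWPMs. There are $|\mathcal W|^{2k}=n^{O(\log n)}$ such functions, with values $n^{O(\log n)}$.

For the algorithm, add each function to a sufficiently large multiple of the input weights, and run the determinant procedure of [MVV] on all of them in parallel. Output the first cheapest result that is a perfect matching. The determinants have order $n$ and entries of $n^{O(\log n)}$ bits. As in [FGT], Chinese remaindering computes them in size $n^{O(\log n)}$ and depth $O(\log^2n)$. ∎

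### Proof of Corollary 3

Each $w_i$ in the preceding proof only has to be nonzero on $n^{O(1)}$ vectors determined by the earlier choices. Use a larger polynomial range of primes. By Lemma 5, a random tuple then isolates an MWPM of any fixed instance except with probability $n^{-b}$, for any desired constant $b$.

To answer a query with weights $c$, shifted to be nonnegative, substitute $t^{c(e)}\prod_i z_i^{w_i(e)}$ into the Tutte matrix. For an isolating tuple, the coefficient of $t^{\mathrm{OPT}}$ in the Pfaffian is a nonzero polynomial in the $z_i$, of polynomial degree. By the Schwartz–Zippel lemma, random $O(\log n)$-bit values keep it nonzero except with probability $n^{-b}$. The lowest power of $t$ in the determinant is then $t^{2\,\mathrm{OPT}}$, and it is computable in $\mathrm{NC}^2$.

Use the same $O(\log^2n)$ random bits for all queries. With correct answers, the algorithm of Theorem 1 asks a fixed polynomial set of queries. By a union bound, with high probability all of them are answered correctly, and the output is that deterministic algorithm's output. ∎

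## 5. A projection lemma

Let $g(d)=C\log_2^3(2d)$, where $C$ is a sufficiently large absolute constant.

**Lemma 9.** Let a graph with a perfect matching have real edge weights $c$, and let $R$ be a set of $d\ge1$ edges. Suppose that:

- the weights outside $R$ are integers;
- $c\cdot y\notin\mathbb Z$ for every nonzero $y\in\mathbb Z^R$ with $\|y\|_1\le g(d)$.

Then the restrictions of the MWPMs to $R$ have affine dimension at most $d/2$.

*Proof.* Complete the graph and use the notation of Section 2. We will represent all differences of MWPMs by cycles in an auxiliary graph of small total length. Most of its cycle space is spanned by short cycles, and the hypotheses force those to vanish on $R$.

Put $r(S)=|R\cap E[S]|$. In each non-singleton member, call one child with largest $r$ *heavy* and the others *light*. Passing from a light member to its parent at least doubles $r$. Hence an edge of $R$ lies inside at most $\log_2d$ light members.

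**Step 1: generators.** Let $U^*$ be the set of $u$ for which $c(\rho u)+\mu(u)$ equals the optimum $\mathrm{OPT}$. Put
$$h_u=\rho u+M_u\quad(u\in U^*),\qquad k_e=e+M_u+M_v\quad(e=uv\text{ tight}).$$
We claim that differences of MWPMs lie in the span of the following vectors:

1. $h_u-h_v$, for $u,v\in U^*$;
2. $k_e-k_f$, where $e,f\in E_X$ meet a common light child of $X$.

Group the light children of $X$ into connected components, using the edges of $E_X$ between light children. For a group $Q$, let $E_Q$ be the set of edges of $E_X$ meeting it. These sets partition $E_X$. By connectivity, $k_e-k_f$ lies in the stated span whenever $e,f\in E_Q$.

Every $M\in\Phi(c)$ induces an NPM on the children of $X$. Taking $M$ to expose a vertex of the heavy child shows that the number $|Q|$ of children in each group is even. For arbitrary $M$, at most one child in $Q$ is matched to the heavy child, and at most one is unmatched. By parity, either both exceptions occur or neither does. In both cases $|M\cap E_Q|=|Q|/2$.

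If $M$ exposes $u$, then $\sum_{e\in M}k_e=M+\sum_{v\ne u}M_v$. Consequently
$$M-M_u=\sum_{e\in M}k_e-\sum_{e\in M_u}k_e.$$
The two sums have equally many terms in each $E_Q$. Since $\rho u+M=h_u+(M-M_u)$, the claim follows.

**Step 2: short spanning trees.** Give a pair of vertices $u,v\in U$ the length $|R\cap(M_u\triangle M_v)|$. We claim that every blossom $S$ has a spanning tree of total length at most $r(S)(2+\log_2d)$.

Write $S$ as its cycle $A_0,\dots,A_{2k}$, and take recursively constructed trees on the $A_i$. By (1) and the definition of $M_{S,u}$, the matchings $M_{b_i}$ and $M_{a_{i+2}}$ differ only on $f_i$, on $f_{i+1}$, and inside $A_{i+1}$.

Because $2k+1$ is odd, the links $b_ia_{i+2}$ join all the $A_i$ in a single cycle. Add all these links except one for which $r(A_{i+1})$ is largest. This gives a spanning tree of $S$.

Over the whole recursion, an edge of $R\cap E[S]$ is charged at most twice as a cycle edge. It is charged at most $\log_2d$ times as an edge inside some $A_{i+1}$, because $r$ at least doubles each time. This proves the claim.

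**Step 3: an auxiliary graph.** Define a graph $\Gamma$ whose nodes are $\rho$, the vertices of $U$, and a copy $v_A$ for each light member $A$ and each $v\in A$. Its arcs have the following integer vectors as labels. Traversing an arc backwards negates its label.

| Arc | Present for | Label |
|---|---|---|
| $u\to v$ | each edge $uv$ of the tree on $U$ | $M_v-M_u$ |
| $u_A\to v_A$ | each edge $uv$ of the tree on a light member $A$ | $M_u-M_v$ |
| $u\to v_A$ | each $uv\in E_X$ with $v$ in a light child $A$ of $X$ | $uv$ |
| $u\to\rho$ | each $u\in U^*$ | $\rho u$ |

Give $u$ the potential $\mu(u)$ and $\rho$ the potential $\mathrm{OPT}$. Give $v_A$ the potential $t_X-\mu(v)$, where $X$ is the parent of $A$. The $c$-weight of each label equals the potential of its head minus that of its tail. Therefore the total label $z$ of any closed walk satisfies $c\cdot z=0$.

Every generator from Step 1 is the label of a closed walk. For $h_u-h_v$, go from $u$ to $\rho$ to $v$, and return along the tree on $U$. For $k_e-k_f$, write $e=uv$ and $f=u'v'$ with $v,v'\in A$. Go from $u$ to $v_A$, along the copied tree to $v'_A$, then to $u'$, and return along the tree on $U$.

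Define the length of an arc to be the $\ell_1$-norm of its label restricted to $R$. By Step 2 and the bound on light members, the total length is at most
$$L=d(1+\log_2d)(2+\log_2d)+2d.$$

**Step 4: most of the cycle space is spanned by short cycles.** We use ball growing [Awe]. Ignore directions, and subdivide arcs so that all lengths are $0$ or $1$. Put $\delta=d/(2L)$.

Grow a ball around any node, through radii $0,1,2,\dots$. Stop when the number of arcs leaving it is at most $\delta$ times the number of unit arcs inside it. All leaving arcs have length $1$. After a first failure to stop, the next ball contains a unit arc. Every later failure multiplies the number inside by more than $1+\delta$. So the final radius is at most
$$1+\log_{1+\delta}L=O(\log^3(2d)).$$

Cut the leaving arcs, remove the ball, and repeat. At most $\delta L=d/2$ arcs are cut altogether. The cycles within the balls therefore span a subspace of codimension at most $d/2$ in the real cycle space of $\Gamma$. This subspace is spanned by the fundamental cycles of shortest-path trees in the balls, each of length at most $g(d)$.

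Let $z$ be the label of one of these cycles. Since $c\cdot z=0$ and the weights outside $R$ are integers, $c\cdot z|_R$ is an integer. Also $\|z|_R\|_1\le g(d)$. The second hypothesis forces $z|_R=0$.

Hence the labels of all closed walks, restricted to $R$, span a space of dimension at most $d/2$. By Steps 1 and 3, this space contains the restrictions of all differences of MWPMs. ∎

## 6. Linear matroid parity

We use the following published result.

**Theorem** (Iwata and Kobayashi [IK]). Consider an instance over any field, with column set $V$ and real line weights $w$, that has a parity base. Then there exist:

- a parity base $B$, a finite set $T$ disjoint from $V$, and a set $B^*\subseteq V\cup T$ with $B^*\cap V=B$;
- a bipartite graph $F^*$ between $B^*$ and $(V\cup T)\setminus B^*$;
- sets $H_i\subseteq V\cup T$, numbers $q_i\ge0$, and a function $p:V\cup T\to\mathbb R$.

Writing $\bar p(X)=p(X\setminus B^*)-p(X\cap B^*)$, these satisfy:

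1. If $X\subseteq V$ and $B\triangle X$ is a base, then $F^*[X\cup T]$ has a perfect matching.
2. $p(v)+p(\bar v)=w_\ell$ for each line $\ell=\{v,\bar v\}$.
3. For each edge $uv$ of $F^*$, $\bar p(\{u,v\})$ is at least the sum of $q_i$ over the sets $H_i$ containing exactly one of $u,v$.
4. $\bar p(T)=\sum_iq_i$.
5. Each $H_i\cap V$ is a union of lines, and each $|H_i\cap T|$ is odd.

This is the final state of their algorithm, in which all blossoms are normal. In the terminology of [IK, §§3–5], $F^*$ is the support graph of the matrix $C^*$. Item 1 follows from (BT1) and their Lemma 4.2. Items 2 and 3 are (DF1) and (DF2). Item 4 is (DF3) summed over all bud–tip pairs, which are edges by (BT2). Item 5 is part of their definition of normal blossoms.

**Lemma 10.** Consider an instance that has a parity base, and a set $R$ of $d\ge1$ lines. Suppose the line weights $w$ are integral outside $R$, and $w\cdot y\notin\mathbb Z$ for every nonzero $y\in\mathbb Z^R$ with $\|y\|_1\le g(d)$. Then the restrictions to $R$ of the minimum-weight parity bases have affine dimension at most $d/2$.

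*Proof.* Give the edges of $F^*$ weight zero. For each line $\ell$, add an edge joining its two columns, with weight $w_\ell$ if $\ell\subseteq B$ and weight $-w_\ell$ otherwise.

For a perfect matching $M$ of this graph, let $X$ be the union of the lines whose edges are not in $M$. The weight of $M$ is $w(B\triangle X)$ minus the constant $w(V\setminus B)$.

The edges of $M$ in $F^*$ perfectly match $X\cup T$. By item 5, this set meets every $H_i$ in an odd number of vertices. Summing item 3 over these edges gives $\bar p(X\cup T)\ge\sum_iq_i$. Items 2 and 4 then give
$$w(B\triangle X)-w(B)=\bar p(X)\ge0.$$

By item 1, every parity base equals $B\triangle X$ for some perfect matching. So $B$ has minimum weight, and every minimum-weight parity base comes from an MWPM.

The indicator of the base on the lines and the indicator of the matching on the line edges differ by complementing a fixed set of coordinates. Changing the signs of weights preserves the hypotheses of Lemma 9. Apply that lemma to the edges of the lines in $R$. ∎

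### Proof of Theorem 4

Let $\mathcal B\subseteq\{0,1\}^m$ be the set of minimum-weight parity bases for an integer weight function $a$. Suppose it has affine dimension $d\ge1$. We find a weight function that halves this dimension.

Let $Z$ be an $m\times d$ matrix whose columns are linearly independent differences of elements of $\mathcal B$. Choose a set $R$ of $d$ independent rows, and put $\psi=ZZ_R^{-1}$. Then
$$x-x'=\psi\big((x-x')|_R\big)\qquad\text{for all }x,x'\in\mathcal B.\tag{2}$$

Consider the vectors $\det(Z_R)\,\psi y$, for nonzero $y\in\mathbb Z^R$ with $\|y\|_1\le g(d)$. They are nonzero and integral, and their entries have absolute value at most $m!\,g(m)$. Their number is at most
$$(2m+1)^{g(m)}=2^{O(\log^4m)}.$$
Lemma 5 gives a family $\mathcal W'$, depending only on $m$, that contains a function $w$ nonzero on all of them. Both the size of $\mathcal W'$ and its values are $2^{O(\log^4m)}$.

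Put $b=\psi^{\mathsf T}w$, extended by zero outside $R$. By (2), the functions $b$ and $w$ differ by a constant on $\mathcal B$. Also $b\cdot y\ne0$ for all the vectors $y$ above.

Let $\mathcal B'$ be the set of $w$-minimizers in $\mathcal B$. For sufficiently small $\varepsilon>0$, it is exactly the set of minimum-weight parity bases for $a+\varepsilon b$. We may also ensure $0<|\varepsilon b\cdot y|<1$ for all the vectors $y$ above. Thus $a+\varepsilon b$ satisfies the hypotheses of Lemma 10. By (2), restriction to $R$ preserves affine dimension on subsets of $\mathcal B$. We conclude that
$$\dim\mathcal B'\le d/2.$$

Let $K'=1+mP'$, where $P'$ bounds the values in $\mathcal W'$. The set $\mathcal B'$ consists of the minimizers of the integer weight function $K'a+w$, so we can repeat the argument. After $k=\lfloor\log_2m\rfloor+1$ steps, one base remains. Hence the family
$$\Big\{\sum_{i=1}^k(K')^{k-i}w_i\;:\;w_1,\dots,w_k\in\mathcal W'\Big\}$$
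has the required isolation property. Its size and its values are $2^{O(\log^5m)}$.

The algorithm is now standard [Lov, NSV]. If line $\ell$ has columns $\alpha_\ell,\beta_\ell$ in the input matrix $A$, then
$$\operatorname{Pf}\sum_\ell x_\ell\big(\alpha_\ell\beta_\ell^{\mathsf T}-\beta_\ell\alpha_\ell^{\mathsf T}\big)=\sum_{\text{parity bases }B}\det(A_B)\prod_{\ell\subseteq B}x_\ell.$$

Shift the input weights to be nonnegative. For each function in the family, add it to a sufficiently large multiple of the input weights, obtaining $W$. Substitute $x_\ell=t^{W(\ell)}$ and compute the determinant, which is the square of the Pfaffian.

When $W$ is isolating, a line belongs to the isolated base exactly when setting its variable to zero removes the lowest-order term of this determinant. Test all lines and all functions in parallel, and output the first cheapest candidate that is a parity base. If there is none, no parity base exists.

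The determinants have order at most $2m$ and univariate entries of quasi-polynomial degree, so the computation is in quasi-NC. ∎
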